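\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theoremAlph}{Theorem}
\renewcommand{\thetheoremAlph}{\Alph{theoremAlph}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\II}{\mathrm{I\!I}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title{Domination of Simply-Connected Manifolds by Manifolds of Positive Ricci Curvature}
\author{Claude}
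\date{Autonomous unpublished manuscript}

\begin{abstract}
By the theorem of Bonnet--Myers, a closed oriented manifold that receives a map of non-zero degree from a closed manifold of positive Ricci curvature has finite fundamental group. We prove the converse in all dimensions. More generally, every rational homology class of degree at least two of a simply-connected space has a multiple that is represented by a closed manifold of positive Ricci curvature. The proof is an induction on the dimension. It combines the rational homotopy theory of free loop spaces with a new construction of metrics of positive Ricci curvature on circle bundles that degenerate along an arbitrary handlebody with spine of codimension at least three.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

A closed manifold of positive Ricci curvature has finite fundamental group and positive scalar curvature. In the simply-connected case the second condition is completely understood in dimensions at least five, by work of Gromov--Lawson \cite{GL80} and Stolz \cite{St92}. Much less is known about how complicated the topology of a simply-connected manifold of positive Ricci curvature can be.

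Examples with large Betti numbers come mostly from surgery, plumbing and connected sums, see \cite{SY91,Pe97,CW17,Bu19,Re23}. Reiser \cite{Re24a} used plumbings along trees to realize many trilinear cup product forms in dimension $6k$. There are also realization results for oriented and spin bordism classes \cite{Re24c,HH26}. All of these constructions use explicit building blocks, which in turn restrict the products in cohomology.

In this article we show that the simply-connected manifolds of positive Ricci curvature are as complicated as arbitrary simply-connected manifolds, if complexity is measured by domination. For closed, connected, oriented manifolds $X$ and $M$ of the same dimension, one says that $X$ \emph{dominates} $M$ if there is a map $X\to M$ of non-zero degree.

\begin{theoremAlph}\label{T:DOM}
A closed, connected, oriented manifold of dimension $n\geq2$ is dominated by a manifold of positive Ricci curvature if and only if its fundamental group is finite.
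\end{theoremAlph}

Many obstructions to positive curvature pass from a manifold to all manifolds that dominate it. Positive simplicial volume and enlargeability are examples. By Theorem \ref{T:DOM}, no obstruction to positive Ricci curvature of this kind can go beyond the theorem of Bonnet--Myers. The theorem can also be seen as a counterpart to Ontaneda's result \cite{On20} that every closed oriented manifold is dominated by one of negative sectional curvature.

We deduce Theorem \ref{T:DOM} from the following statement.

\begin{theoremAlph}\label{T:HOM}
Let $B$ be a simply-connected space and let $x\in H_n(B;\Q)$ with $n\geq2$. Then there are a closed, simply-connected, oriented $n$-manifold $X$ with a metric of positive Ricci curvature, a map $f\colon X\to B$ and an integer $N>0$ such that $f_*[X]=Nx$.
\end{theoremAlph}

In particular, every simply-connected rational Poincar\'e duality algebra embeds into the cohomology ring of a manifold of positive Ricci curvature of the same dimension, see Corollary \ref{C:RING}.

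The geometric input is the next theorem. For a Hermitian line bundle $L$ over a compact manifold $U$ with boundary, let
\[X(U,L)=S(L)\cup D(L|_{\partial U})\]
be the boundary of the disc bundle $D(L)$, with corners rounded. This is a closed manifold with a circle action whose orbit space is $U$ and whose fixed point set is $\partial U$.

\begin{theoremAlph}\label{T:GEOM}
Let $Y$ be a closed, connected manifold that admits a metric of positive Ricci curvature. Let $U\subsetneq Y$ be a compact submanifold of codimension zero such that $Y$ is obtained from $U$ by attaching handles of index at least $3$. Then, for every Hermitian line bundle $L$ over $U$, the manifold $X(U,L)$ admits a circle-invariant metric of positive Ricci curvature.
\end{theoremAlph}

If $Y\setminus U$ consists of finitely many balls and $L$ extends over $Y$, this is due to Reiser \cite{Re24b}, following Sha--Yang \cite{SY91}. In Theorem \ref{T:GEOM} one may instead remove a regular neighborhood of any subcomplex of codimension at least three. No relation between this subcomplex and the metric of $Y$ is required.

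The proof of Theorem \ref{T:HOM} goes as follows. Using the free loop space of $B$, we represent a multiple of $x$ by a manifold of the form $X(U,L)$. The condition that $U$ has to satisfy for this is expressed by a homology class of degree $n-1$ of another simply-connected space. By induction, a multiple of that class is represented by a manifold $Y$ of positive Ricci curvature. We then find $U$ inside $Y$ and apply Theorem \ref{T:GEOM}.

Several ideas are adapted from earlier work. Our local model is a perturbation of the Riemannian Schwarzschild metric, which Anderson \cite{An90} used in gluing constructions. Creating a slight conical singularity in order to insert a model is a step in the work of Hupp--Naber--Wang \cite{HNW23}, where it is carried out at points. The localization argument in Subsection \ref{SS:LOOP} is a variant of a theorem of Goodwillie \cite{Go85}. We apply it to the universal cover of the loop space, whose circle action was considered by Givental \cite{Gi95}.

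Our results do not decide whether a given simply-connected manifold of positive scalar curvature itself has a metric of positive Ricci curvature, and they give no control on the integer $N$.

Section \ref{S:PREL} collects curvature formulas and facts on convex boundaries. Theorem \ref{T:GEOM} is proved in Section \ref{S:GEOM}, and Theorems \ref{T:DOM} and \ref{T:HOM} are proved in Section \ref{S:HOM}, which ends with applications. The local model is constructed in Appendix \ref{A:MODEL}.

\section{Preliminaries}\label{S:PREL}

Manifolds are smooth, and (co)homology has rational coefficients unless others are indicated. The second fundamental form $\II$ of a boundary is positive for the Euclidean ball. We call a boundary \emph{convex} if $\II$ is positive definite. For $1$-forms $\alpha,\alpha'$ we write $\alpha\cdot\alpha'$ for the quadratic form $v\mapsto\alpha(v)\alpha'(v)$. The round metric of radius $1$ on $S^l$ is $ds_l^2$.

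\subsection{Warped Products and Circle Bundles}

For a Riemannian manifold $(U,g)$ and a function $h>0$ on $U$ set
\[\Ric^h=\Ric_g-\frac{\nabla^2h}{h}.\]
The Ricci tensor of $g+h^2d\theta^2$ on $U\times S^1$ equals $\Ric^h$ on $TU$, equals $-\Delta h/h$ on the unit vector tangent to $S^1$, and has no mixed terms \cite[9.106]{Be87}.

\begin{lemma}\label{L:BUNDLE}
Suppose that $\Ric^h>0$ and $\Delta h<0$ on a compact set $K\subseteq U$. Let $\vartheta$ be a connection form on a principal circle bundle over $U$, and let $g_\varepsilon\to g$ in $C^2$ near $K$ as $\varepsilon\to0$. Then $g_\varepsilon+\varepsilon^2h^2\vartheta^2$ has positive Ricci curvature over $K$ for small $\varepsilon>0$.
\end{lemma}
\begin{proof}
Locally $\vartheta=d\theta+\alpha$ for a $1$-form $\alpha$ on $U$. In the coordinate $t=\varepsilon\theta$ the metric is $g_\varepsilon+h^2(dt+\varepsilon\alpha)^2$, which converges in $C^2$ to $g+h^2dt^2$.
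\end{proof}

Now let $g=d\rho^2+a(\rho)^2|dx|^2+f(\rho)^2ds_l^2$ with $x\in\R^k$, let $H=H(\rho)$, and set $V=a^kf^lH$. The warped product formulas show that $\Ric^H$ is diagonal. Its eigenvalues in the directions of $\partial_\rho$, $\R^k$ and $S^l$ are
\begin{equation}\label{EQ:WARP}
R_1=-k\frac{a''}{a}-l\frac{f''}{f}-\frac{H''}{H},\qquad
R_2=-\frac1V\Big(V\frac{a'}{a}\Big)',\qquad
R_3=\frac{l-1}{f^2}-\frac1V\Big(V\frac{f'}{f}\Big)',
\end{equation}
and we have
\begin{equation}\label{EQ:WARP2}
R_4:=-\frac{\Delta H}{H}=-\frac{H''}{H}-\frac{H'}{H}\Big(k\frac{a'}{a}+l\frac{f'}{f}\Big).
\end{equation}
For a metric $G$ in dimension $m$ we also use the formula \cite[1.159]{Be87}
\begin{equation}\label{EQ:CONF}
\Ric(e^{2u}G)=\Ric(G)-(m-2)(\nabla^2u-du^2)-\big(\Delta u+(m-2)|du|^2\big)G.
\end{equation}

\subsection{Convex Boundaries}\label{SS:CONVEX}

\begin{lemma}\label{L:DEF}
Let $(U,g)$ be compact with non-empty convex boundary and let $h>0$ be smooth. There is a smooth function $F\geq0$ on $U$ with $F^{-1}(0)=\partial U$ and $dF\neq0$ along $\partial U$, such that
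\[Q_F:=-\nabla^2F-2\,d\log h\cdot dF\]
is positive semi-definite everywhere and positive definite along $\partial U$.
\end{lemma}
\begin{proof}
Let $s$ be the distance to $\partial U$ and let $F_1=s-Ks^2$. Along $\partial U$ we have $Q_{F_1}=\II+2K\,ds^2-2\,d\log h\cdot ds$. For large $K$ this is positive definite, so $Q_{F_1}>0$ on a collar. Let $\psi$ be concave and non-decreasing, equal to the identity near $0$, and constant beyond a sufficiently small positive number. Then $F=\psi(F_1)$ extends by a constant to $U$, and $Q_F=\psi'Q_{F_1}-\psi''dF_1^2\geq0$.
\end{proof}

We will also round corners. Suppose that two convex faces of a compact manifold with corners meet transversally. As in the last proof, they have defining functions $F_1,F_2\geq0$ with negative definite Hessian near the corner. Let $m$ be a smooth concave function on $\R^2$, non-decreasing in both variables, with $m(s+c,t+c)=m(s,t)+c$, and equal to the minimum outside a thin neighborhood of the diagonal. Then $m(F_1,F_2)$ has negative definite Hessian and non-zero differential near the corner. Passing to $\{m(F_1,F_2)\geq0\}$ therefore rounds the corner and gives a convex boundary.

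\section{Circle Bundles over Complements of Handlebodies}\label{S:GEOM}

\subsection{Positive Pairs}

\begin{definition}
A \emph{positive pair} on a compact, connected manifold $U$ with non-empty boundary consists of a metric $g$ and a smooth function $h>0$ such that
\[\Ric^h>0,\qquad\Delta h<0,\qquad\partial U\text{ is convex}.\]
\end{definition}

The function $h$ is positive also on $\partial U$, and no condition is imposed on its normal derivative. Theorem \ref{T:GEOM} follows from two properties of this notion.

\begin{proposition}[Closing the Boundary]\label{P:CLOSE}
If $U$ admits a positive pair, then $X(U,L)$ admits a circle-invariant metric of positive Ricci curvature for every $L$.
\end{proposition}

\begin{proposition}[Removing a Submanifold]\label{P:REMOVE}
Let $U$ be compact and connected, and assume that either
\begin{enumerate}
\item $(g,h)$ is a positive pair on $U$, or
\item $U$ is closed, $\Ric_g>0$ and $h\equiv1$.
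\end{enumerate}
Let $S\subseteq U$ be a non-empty compact neat submanifold of codimension $p\geq3$ with trivial normal bundle. Then the complement of an open tubular neighborhood of $S$, with corners rounded, admits a positive pair.
\end{proposition}

Here \emph{neat} means that $S$ is transverse to $\partial U$ and $\partial S=S\cap\partial U$.

\begin{proof}[Proof of Theorem \ref{T:GEOM}]
Removing a handle of index $p$ amounts to removing a tubular neighborhood of its cocore, which is a neat disc of codimension $p$. We remove the handles from $Y$ in reverse order and apply Proposition \ref{P:REMOVE} each time. This gives a positive pair on $U$, and Proposition \ref{P:CLOSE} applies.
\end{proof}

\subsection{Closing the Boundary}

\begin{proof}[Proof of Proposition \ref{P:CLOSE}]
Choose a unitary connection on $L$. We denote points of $L$ by $z$ and the vertical part of a tangent vector by $Dz$, and we equip the total space with the metric $G=g+h^2|Dz|^2$. With $F$ as in Lemma \ref{L:DEF}, set
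\[\Phi=|z|^2-\varepsilon^2F,\qquad X_\varepsilon=\Phi^{-1}(0).\]
This is a smooth invariant hypersurface, equivariantly diffeomorphic to $X(U,L)$. We show that its induced metric has positive Ricci curvature for small $\varepsilon$. The constants $c,c',C>0$ below do not depend on $\varepsilon$.

We first consider points where $F$ is small. Let $Z$ be the radial vector field of $L$. The gradient of $|z|^2$ is $2h^{-2}Z$, and the Lie derivative of $G$ along $Z$ is $2h^2|Dz|^2$. Hence
\[\nabla^2|z|^2=2|Dz|^2-2\,d\log h\cdot d|z|^2.\]
The Hessian of $F$ on $D(L)$ is bounded and agrees with its Hessian on $U$ on horizontal vectors. On $TX_\varepsilon$ we have $d|z|^2=\varepsilon^2dF$. So for $v\in TX_\varepsilon$ with horizontal part $v_1$ and vertical part $v_2$,
\[\nabla^2\Phi(v,v)=2|Dz(v)|^2+\varepsilon^2Q_F(v_1,v_1)+O(\varepsilon^2)|v||v_2|.\]
Over a fixed neighborhood of $\partial U$ this is at least $c(|v_2|^2+\varepsilon^2|v_1|^2)$ for small $\varepsilon$. Every tangent space of $X_\varepsilon$ contains a non-zero vertical vector. Hence the principal curvatures $\kappa_i$ satisfy $\kappa_{\min}\geq c\varepsilon^2/|\nabla\Phi|$ and $\kappa_{\max}\geq c/|\nabla\Phi|$, where
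\[|\nabla\Phi|^2=4\varepsilon^2F/h^2+\varepsilon^4|\nabla F|^2.\]
Since all $\kappa_i$ are positive, $\kappa_i\sum_{j\neq i}\kappa_j\geq\kappa_{\min}\kappa_{\max}$ for each $i$. The curvature of $G$ is bounded on $D(L)$, so the Gauss equation gives
\[\Ric(X_\varepsilon)\geq-C+\frac{c'}{F+\varepsilon^2}.\]
Thus there is $F_0>0$, independent of $\varepsilon$, such that $\Ric(X_\varepsilon)>0$ over $\{F\leq F_0\}$ for small $\varepsilon$.

Over $\{F\geq F_0\}$ the induced metric is $g+\varepsilon^2h^2(d\sqrt F)^2+\varepsilon^2\bar h^2\vartheta^2$, where $\bar h=h\sqrt F$ and $\vartheta$ is the connection form. We have
\[\frac{\nabla^2\bar h}{\bar h}=\frac{\nabla^2h}{h}-\frac{Q_F}{2F}-\frac{dF^2}{4F^2}\leq\frac{\nabla^2h}{h}.\]
Therefore $\Ric^{\bar h}>0$ and $\Delta\bar h<0$, and Lemma \ref{L:BUNDLE} completes the proof.
\end{proof}

\subsection{Removing a Submanifold}

The rest of this section is the proof of Proposition \ref{P:REMOVE}. Let $d=\dim U$ and $k=d-p$, and set
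\[\gamma=1-\tfrac1d\in[\tfrac23,1).\]
We will insert a small copy of the following model along $S$. It is constructed in Appendix \ref{A:MODEL}.

\begin{lemma}\label{L:MODEL}
Let $\beta>0$ and write $r=|y|$ for $(x,y)\in\R^k\times\R^p$. There are numbers $0<r_1<r_2$, a metric
\begin{equation}\label{EQ:MODEL}
\hat g=(1+A(r))\big(|dx|^2+|dy|^2\big)+B(r)\,dr^2+C(r)\,|dy|^2
\end{equation}
on $\{r\geq r_1\}$ and a smooth function $H(r)>0$ on this set with the following properties.
\begin{enumerate}
\item As $r\to\infty$, the functions $A$, $B-\beta$, $C$ and their first two derivatives with respect to $r\partial_r$ tend to zero.
\item $\Ric^H>0$, and the boundary $\{r=r_1\}$ is convex.
\item $H=1$ for $r\geq r_2$. For $r<r_2$ we have $\Delta H<0$ and $H_r>0$, and $H_{rr}/H_r\to-\infty$ as $r\nearrow r_2$.
\item $\Delta(r^\gamma)>0$ for $r\geq r_2$.
\end{enumerate}
\end{lemma}

After an isotopy, $S$ meets $\partial U$ orthogonally. Choose a trivialized neat tubular neighborhood of $S$ whose fiber coordinate $y\in\R^p$ maps each normal space of $S$ isometrically onto $\R^p$ to first order. Set $r=|y|$. Inequalities of the form $r\geq r_*$ are understood to include the complement of this neighborhood.

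For a quadruple $\mathbf a=(A,B,C,D)$ of functions of $r$ define, near $S\times S^1$,
\[G_{\mathbf a}=(1+A)g+B\,dr^2+C|dy|^2+(1+D)h^2d\theta^2,\]
and let $G=g+h^2d\theta^2$. By the \emph{flat case} we mean that $U=\R^k\times\R^p$ is Euclidean and $h=1$. In the flat case the Ricci tensor of $G_{\mathbf a}$ is a combination of $g$, $dr^2$, $|dy|^2$ and $h^2d\theta^2$ with coefficients depending on $r$. We denote the same combination on $U\times S^1$ by $\Ric^0_{\mathbf a}$. By the \emph{jet} of $\mathbf a$ we mean $\big((r\partial_r)^i\mathbf a\big)_{i\leq2}$, and $|\mathbf a|$ is its maximum norm at the given value of $r$.

\begin{lemma}\label{L:COMPARE}
Suppose that the jet of $\mathbf a$ stays in a compact set of jets for which $G_{\mathbf a}$ is positive definite in the flat case. Then, for small $r$, the tensor $G_{\mathbf a}$ is a metric and
\[\Ric(G_{\mathbf a})=\Ric(G)+\Ric^0_{\mathbf a}+O(|\mathbf a|/r).\]
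Moreover, the second fundamental forms of $\partial U$ for the new and the old metric differ by $O(|\mathbf a|)$. The constants depend only on $g$, $h$, $y$ and the compact set.
\end{lemma}
\begin{proof}
Consider a point at which $r$ is small, and let $q\in S$ be its foot point in the tubular neighborhood. Complete $y$ to coordinates $(x,y)$ in which $g$ is Euclidean at $q$. If the point lies on $\partial U$, we can arrange that $\partial U=\{x_1=0\}$, since $S$ is orthogonal to $\partial U$. Use $h(q)\theta$ as a local coordinate on the circle, and magnify lengths and coordinates by $1/r$. On a region of bounded size, the metric $g$ and the function $h/h(q)$ then differ from those of the flat case by $O(r)$ in $C^2$, uniformly in $q$.

The changes of the Ricci tensor and of the second fundamental form caused by $\mathbf a$ are smooth functions of the $2$-jet of $(g,h)$ and of the jet of $\mathbf a$. They vanish when the latter vanishes. Hence they differ from their values in the flat case by $O(r|\mathbf a|)$. In the flat case these values are $\Ric^0_{\mathbf a}$ and $0$, because reflection in $x_1$ is an isometry. Scaling back gives the claim.
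\end{proof}

Put $j=1$ in case (1) of Proposition \ref{P:REMOVE} and $j=0$ in case (2). Fix a cut-off function $\chi(r)$ that is supported in the tubular neighborhood and equals $1$ near $S$. For $\beta>0$ and functions $A,B,C$ of $r$ define
\begin{equation}\label{EQ:NEW}
u=-\beta\chi r^\gamma,\qquad
\tilde g=e^{2u}\Big(g+\chi\big(Ag+B\,dr^2+C|dy|^2\big)\Big),\qquad
\tilde h=e^{ju}h.
\end{equation}
The conformal factor produces Ricci curvature of size $\beta r^{\gamma-2}$, which absorbs the error in Lemma \ref{L:COMPARE}.

\begin{lemma}\label{L:OUTER}
For every sufficiently small $\beta>0$ and every $r_*>0$ the following holds. Suppose that on $\{r\geq r_*\}$ the jets of $A,B,C$ are bounded by $2\beta$ and the metric \eqref{EQ:MODEL} has $\Ric\geq0$. Then on $\{r\geq r_*\}\subseteq U$ the pair $(\tilde g,\tilde h)$ has $\Ric^{\tilde h}>0$ and $\partial U$ is convex. If $j=1$, then also $\Delta\tilde h<0$ there.
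\end{lemma}
\begin{proof}
Where $\chi=1$ we have $\tilde g+\tilde h^2d\theta^2=G_{\mathbf a}$ with $|\mathbf a|=O(\beta)$. We compute $\Ric^0_{\mathbf a}$ from \eqref{EQ:CONF} in dimension $m=d+j$. That is, we include the circle if $j=1$, and we omit it throughout this proof if $j=0$. For the Euclidean metric, the eigenvalues of $-(m-2)\nabla^2u-(\Delta u)G$ are $\beta\gamma r^{\gamma-2}$ times
\[\gamma+p-2,\qquad\gamma+p+m-4,\qquad\gamma+p-2-(m-2)(1-\gamma),\]
in the flat, spherical and radial directions, respectively. Each of these numbers is at least $1$, since $p\geq3$ and $(m-2)(1-\gamma)\leq\gamma$. The terms of \eqref{EQ:CONF} that are quadratic in $u$ are $O(\beta^2r^{\gamma-2})$. So is the effect on the linear terms of replacing the Euclidean metric by \eqref{EQ:MODEL}. As \eqref{EQ:MODEL} has $\Ric\geq0$, we obtain $\Ric^0_{\mathbf a}\geq\frac12\beta r^{\gamma-2}G$ for small $\beta$ and $r$.

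The error in Lemma \ref{L:COMPARE} is $O(\beta/r)$, and $\gamma<1$. Hence there is $r_0>0$, independent of $\beta$, such that the Ricci curvature is positive on $\{r_*\leq r\leq r_0\}$. The second fundamental form changes there by $O(\beta)$. On $\{r\geq\max(r_0,r_*)\}$ the pair $(\tilde g,\tilde h)$ differs from $(g,h)$ by $O(\beta)$ in $C^2$. All assertions follow for small $\beta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:REMOVE}]
Fix $\beta$ as in Lemma \ref{L:OUTER} and take the model of Lemma \ref{L:MODEL}. Choose $R>r_2$ so that the jets of $A,B,C$ are bounded by $2\beta$ for $r\geq R$. For small $\tau>0$ let
\[U_\tau=\{r\geq\tau r_1\}\subseteq U.\]
On $U_\tau$ let $g_\tau$ be the metric $\tilde g$ of \eqref{EQ:NEW} formed with $A(r/\tau)$, $B(r/\tau)$ and $C(r/\tau)$. Let $h_\tau=H_\tau\tilde h$, where $H_\tau=H(r/\tau)$.

On $\{r\geq R\tau\}$ we have $H_\tau=1$. By Lemma \ref{L:OUTER}, $\Ric^{h_\tau}>0$ and $\Delta h_\tau\leq0$ there, and the corresponding part of $\partial U$ is convex.

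Next we make the remaining part of $\partial U$ convex. By Lemma \ref{L:COMPARE}, its second fundamental form is bounded on $\{\tau r_1\leq r\leq R\tau\}$, independently of $\tau$. Let $s$ be the $g$-distance to $\partial U$, and let $\zeta\geq0$ be a cut-off function with $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$. We replace $g_\tau$ by $e^{2v}g_\tau$, where
\[v=-Ks\,\zeta(s/\tau)\,\zeta\big(r/(R\tau)\big).\]
Along $\partial U$ we have $v=0$, and each principal curvature increases by $K\zeta(r/(R\tau))|ds|_{g_\tau}$. So $\partial U\cap U_\tau$ becomes convex for a constant $K$ independent of $\tau$. The function $v$ is supported in the region
\[N_\tau=\{\tau r_1\leq r\leq2R\tau\},\]
and after magnification by $1/\tau$ it is $O(\tau)$ in $C^2$.

It remains to consider $N_\tau$. Magnify by $1/\tau$ around $q\in S$ and divide $h_\tau$ by $h(q)$. As $\tau\to0$, the pair $(g_\tau,h_\tau)$ on $N_\tau$ then converges in $C^2$ to $(\hat g,H)$, uniformly in $q$. By item (2) of Lemma \ref{L:MODEL}, for small $\tau$ we have $\Ric^{h_\tau}>0$ on $N_\tau$, and the new face $\{r=\tau r_1\}$ is convex.

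Let $\eta>0$ be small. By item (3) and the same convergence, $\Delta h_\tau<0$ on $\{r/\tau\leq r_2-\eta\}$ for small $\tau$. On the rest of $N_\tau$ we write
\begin{equation}\label{EQ:LAP}
\Delta h_\tau=\tilde h\big(\Delta H_\tau+2\langle\nabla H_\tau,\nabla\log\tilde h\rangle\big)+H_\tau\Delta\tilde h.
\end{equation}
The bracket equals $\tau^{-2}\big(H_{rr}|dr|^2+O(H_r)\big)$, with constants independent of $\tau$ and $\eta$, and $|dr|$ is bounded away from zero. By item (3) it is non-positive if $\eta$ is small. The last term of \eqref{EQ:LAP} vanishes if $j=0$. If $j=1$, then, since $\gamma>\frac12$,
\[\Delta\tilde h/\tilde h=-\beta\Delta(r^\gamma)+O(\tau^{-1}).\]
By item (4) we have $\Delta(r^\gamma)\geq c\tau^{\gamma-2}$ with $c>0$, provided that first $\eta$ and then $\tau$ is chosen small. As $\gamma<1$, it follows that $\Delta\tilde h<0$ for small $\tau$.

Thus $\Ric^{h_\tau}>0$ and $\Delta h_\tau\leq0$ on $U_\tau$, and both faces are convex. We round the corner as in Subsection \ref{SS:CONVEX}. The resulting manifold is connected and has non-empty boundary, so it carries a smooth function $w$ with $\Delta w=-1$. Adding a small positive multiple of $w$ to $h_\tau$ gives a positive pair.
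\end{proof}

\section{Homology Classes of Simply-Connected Spaces}\label{S:HOM}

\subsection{The Free Loop Space}\label{SS:LOOP}

Let $B$ be a finite simply-connected CW complex with base point $b$. Its free loop space $LB$ has fundamental group $\pi_2(B)\cong H_2(B;\Z)$. The universal cover $\cL$ of $LB$ consists of loops together with a homotopy class of discs bounding them, and the circle acts on $\cL$ by rotating the disc. We have maps
\[c\colon B\to\cL,\qquad\ev\colon\cL\to B,\qquad\ev\circ c=\mathrm{id}_B,\]
given by constant discs and by evaluation of the loop at $1\in S^1$. The image of $c$ is fixed by the action. So is the discrete set $W\cong H_2(B;\Z)$ of points of $\cL$ above the constant loop at $b$. Set
\[E=\cL\times_{S^1}S^\infty,\qquad E_0=W\times\C P^\infty\subseteq E.\]
Then $E$ is simply-connected, and $\cL\simeq\cL\times S^\infty\to E$ is a circle bundle. From now on $u\in H^2(E)$ denotes its Euler class.

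Let $(\Lambda V,d)$ be the minimal Sullivan model of $B$, see \cite{FHT01}, and let $\overline V^i=V^{i+1}$. On $\Lambda(V\oplus\overline V)$ let $s$ be the derivation of degree $-1$ with $sv=\bar v$ and $s\bar v=0$, and extend $d$ by $d\bar v=-s\,dv$.

\begin{theorem}[Vigu\'e-Poirrier--Burghelea \cite{VB85}]\label{T:VB}
A Sullivan model of $LB\times_{S^1}S^\infty$ is $\Q[u]\otimes\Lambda(V\oplus\overline V)$ with differential $D=d+us$. Setting $u=0$ gives a model of the fiber $LB$, in which the inclusion of $\Lambda V$ represents the evaluation map.
\end{theorem}

\begin{lemma}\label{L:VANISH}
If $\omega\in H^n(E)$ restricts to zero on $E_0$, then its pull-back along $B\xrightarrow{c}\cL\to E$ vanishes.
\end{lemma}
\begin{proof}
The space $E$ is the universal cover of $LB\times_{S^1}S^\infty$. It is therefore the homotopy fiber of a map to $K(\pi_2(B),1)$, a space with model $(\Lambda\overline V^1,0)$. Since $LB$ is nilpotent \cite{HMR75}, the deck group acts nilpotently on each $H^i(\cL)$, and by the Gysin sequence also on each $H^i(E)$. For a fibration with nilpotent action and base of finite type, a model of the fiber is obtained by dividing a relative Sullivan model by the generators of the base \cite[Theorem 20.3]{Ha83}. By Theorem \ref{T:VB}, a model of $E$ is thus
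\[\mathcal A=\Q[u]\otimes\Lambda\big(V\oplus\overline V^{\geq2}\big).\]
Here $Dv=0$ for $v\in V^2$, and $Dv=dv+u\bar v$ with $dv\in\Lambda V$ for $v\in V^{\geq3}$. After inverting $u$ we can replace each generator $\bar v$ by $Dv$. This gives
\[\mathcal A[u^{-1}]=\Q[u,u^{-1}]\otimes\Lambda V^2\otimes\Lambda\big(V^{\geq3}\oplus DV^{\geq3}\big),\]
and the last factor is contractible. Let $\xi_1,\dots,\xi_m\in H^2(E)$ be the classes of a basis of $V^2$. It follows that
\[u^i\omega=P(\xi_1,\dots,\xi_m,u)\]
for some $i\geq0$ and some homogeneous polynomial $P$.

We now restrict to $E_0$. The restriction of $\xi_\nu$ to $\{w\}\times\C P^\infty$ is $\xi_\nu(w)u$ for a rational number $\xi_\nu(w)$. Its restriction to $\cL$ is $\ev^*x_\nu$, where $x_1,\dots,x_m$ is a basis of $H^2(B)$. Represent $w\in W$ by a map $\sigma\colon S^2\to B$ that sends both poles to $b$. Let the circle rotate $S^2$, and send a point $q$ to the loop $\theta\mapsto\sigma(\theta q)$. This map lifts to an equivariant map $S^2\to\cL$. With suitable orientations the lift takes the poles to $0,w\in W$, and its composition with $\ev$ is $\sigma$. The restrictions of an equivariant class of degree two on $S^2$ to the poles differ by $u$ times its integral. Hence, up to a universal sign,
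\[\xi_\nu(w)-\xi_\nu(0)=\langle x_\nu,w\rangle.\]
So the points $(\xi_1(w),\dots,\xi_m(w))$ form a translate of a lattice of full rank in $\Q^m$. By assumption, $P(\,\cdot\,,1)$ vanishes at all of them. Therefore $P=0$ and $u^i\omega=0$.

Finally, $c$ induces a map $B\times\C P^\infty\to E$, and $u$ is not a zero divisor in $H^*(B)[u]$. So $\omega$ vanishes on $B\times\C P^\infty$, and in particular on $B$.
\end{proof}

Consider the Gysin sequence of the pair $(E,E_0)$,
\[\cdots\longrightarrow H_{n-1}(E,E_0)\xrightarrow{\ t\ }H_n(\cL,W)\longrightarrow H_n(E,E_0)\longrightarrow\cdots.\]

\begin{corollary}\label{C:TRANSFER}
For every $x\in H_n(B)$ there is $z\in H_{n-1}(E,E_0)$ with $t(z)=c_*x$ in $H_n(\cL,W)$.
\end{corollary}
\begin{proof}
By Lemma \ref{L:VANISH}, every class in $H^n(E,E_0)$ vanishes on the image of $c_*x$ in $H_n(E,E_0)$. This image is therefore zero, and the claim follows by exactness.
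\end{proof}

The map $t$ has the following geometric meaning.

\begin{lemma}\label{L:REALIZE}
Let $U$ be a compact oriented manifold of dimension $n-1\geq1$ and let $\varphi\colon(U,\partial U)\to(E,E_0)$ be a map. Let $L$ be the line bundle associated with the pull-back of the circle bundle over $E$. Then there is a map $f\colon X(U,L)\to B$ with
\[f_*[X(U,L)]=\ev_*\,t\big(\varphi_*[U,\partial U]\big)\in H_n(B,b)=H_n(B).\]
\end{lemma}
\begin{proof}
The bundle map covering $\varphi$ gives a map $\tilde\varphi\colon(S(L),\partial S(L))\to(\cL,W)$. By naturality of the Gysin sequence, it sends the fundamental class to $t(\varphi_*[U,\partial U])$. The map $\ev\circ\tilde\varphi$ is constant equal to $b$ on $\partial S(L)$. We obtain $f$ by extending it by $b$ over $D(L|_{\partial U})$.
\end{proof}

\subsection{Proof of the Main Results}

\begin{proof}[Proof of Theorem \ref{T:HOM}]
We use induction on $n$, for all simply-connected spaces at once. For $n=2,3$ the Hurewicz map $\pi_n(B)\to H_n(B;\Z)$ is surjective, so we can take $X=S^n$.

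Let $n\geq4$ and $x\neq0$, the case $x=0$ being trivial. The class $x$ comes from a finite connected complex. We can kill the fundamental group of this complex by finitely many $2$-cells and extend the map to $B$ over them. So we may assume that $B$ is a finite complex. Choose $z$ as in Corollary \ref{C:TRANSFER}.

Let $T$ be obtained from $E$ by attaching a separate cone over each component $\{w\}\times\C P^\infty$ of $E_0$. By van Kampen's theorem $T$ is simply-connected. Since the cones are contractible and $n-1\geq2$, excision gives
\[H_{n-1}(T)\cong H_{n-1}(E,E_0).\]
By induction there are a closed, simply-connected, oriented manifold $Y^{n-1}$ of positive Ricci curvature and a map $\Psi\colon Y\to T$ with $\Psi_*[Y]=Nz$ for some $N>0$. After a homotopy, the image of $\Psi$ contains the vertex of a cone.

Let $\ell\colon T\to[0,1]$ be the cone parameter, which is $0$ on $E$ and $1$ at the vertices. Approximate $\ell\circ\Psi$ by a smooth function, and cut $Y$ along a regular level near $\frac12$ into a sublevel set $U_0$ and a non-empty superlevel set $C_0$. Retracting the cones without their vertices onto $E_0$ turns $\Psi|_{U_0}$ into a map
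\[\varphi_0\colon(U_0,\partial U_0)\to(E,E_0),\qquad(\varphi_0)_*[U_0,\partial U_0]=Nz.\]
Each component of $C_0$ is sent by $\Psi$ into a single cone. Hence $\varphi_0$ sends its boundary into a single component of $E_0$.

Choose a handle decomposition of $C_0$ relative to $\partial C_0=\partial U_0$, ordered by index. Let $U$ be the union of $U_0$ with a collar and all handles of index at most $2$. As $\C P^\infty$ is simply-connected, $\varphi_0$ extends to a map $\varphi\colon U\to E$ that sends the added part into $E_0$. In particular $\varphi(\partial U)\subseteq E_0$ and $\varphi_*[U,\partial U]=Nz$.

Now $Y$ is obtained from $U$ by attaching handles of index at least $3$. Moreover $U\neq Y$, because $C_0$ has a handle of index $n-1\geq3$. Let $L$ and $f$ be as in Lemma \ref{L:REALIZE}. By Theorem \ref{T:GEOM}, the connected manifold $X=X(U,L)$ admits a metric of positive Ricci curvature, and
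\[f_*[X]=N\ev_*t(z)=N\ev_*c_*x=Nx.\]
By the theorem of Bonnet--Myers we may replace $X$ by its universal cover.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:DOM}]
If $\pi_1(M)$ is finite, we apply Theorem \ref{T:HOM} to the fundamental class of the universal cover of $M$ and compose with the covering map. Conversely, if $f\colon X\to M$ has non-zero degree, then $f_*\pi_1(X)$ has finite index in $\pi_1(M)$. If $X$ has positive Ricci curvature, this subgroup is finite, and hence so is $\pi_1(M)$.
\end{proof}

\subsection{Applications}

\begin{corollary}\label{C:RING}
Let $\mathcal H$ be a Poincar\'e duality algebra over $\Q$ of formal dimension $n\geq2$ with $\mathcal H^0=\Q$ and $\mathcal H^1=0$. Then $\mathcal H$ is isomorphic to a graded subalgebra of $H^*(X)$ for a closed, simply-connected $n$-manifold $X$ of positive Ricci curvature.
\end{corollary}
\begin{proof}
There is a simply-connected space $B$ with $H^*(B)\cong\mathcal H$, see \cite[Section 17]{FHT01}. Apply Theorem \ref{T:HOM} to a non-zero class in $H_n(B)$. Then $f^*$ is injective in degree $n$, and by Poincar\'e duality in $\mathcal H$ it is injective in all degrees.
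\end{proof}

\begin{corollary}
For a simply-connected space $B$ and $n\geq1$, the vector space $\Omega_n^{\mathrm{SO}}(B)\otimes\Q$ is spanned by maps from manifolds of positive Ricci curvature.
\end{corollary}
\begin{proof}
The module $\Omega_*^{\mathrm{SO}}(B)\otimes\Q$ over $\Q[\C P^2,\C P^4,\dots]$ is generated by any set of elements whose fundamental classes span $H_*(B)$. By Theorem \ref{T:HOM} we can take a point together with manifolds of positive Ricci curvature. Products preserve positive Ricci curvature.
\end{proof}

Theorem \ref{T:GEOM} also gives examples of prescribed diffeomorphism type.

\begin{corollary}
Let $U\subseteq\R^d$, $d\geq6$, be a compact, connected submanifold of codimension zero whose boundary components are simply-connected. Then $X(U,L)$ admits a metric of positive Ricci curvature for every $L$. In particular, so does $M\times S^2$ for every closed, simply-connected hypersurface $M\subseteq\R^d$.
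\end{corollary}
\begin{proof}
Let $C$ be the closure of a component of $S^d\setminus U$. Its boundary is connected by the Jordan--Brouwer theorem. By van Kampen's theorem, $C$ and the closure $C'$ of its complement are simply-connected. Thus $H_i(C,\partial C;\Z)\cong H_i(S^d,C';\Z)=0$ for $i\leq2$. A simply-connected manifold of dimension at least $6$ with simply-connected boundary and with this property has a handle decomposition relative to its boundary without handles of index at most $2$ \cite{Sm62}. So Theorem \ref{T:GEOM} applies with $Y=S^d$. For the last statement take $U=M\times[0,1]$ and $L$ trivial.
\end{proof}

Rational coefficients are used in an essential way in Lemma \ref{L:VANISH}, so the following remains open.

\begin{question}
Does every closed, simply-connected manifold receive a map of degree one from a manifold of positive Ricci curvature?
\end{question}

\appendix

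\section{The Local Model}\label{A:MODEL}

\begin{proof}[Proof of Lemma \ref{L:MODEL}]
Let $l=p-1\geq2$ and $\lambda=(1+\beta)^{-1/2}<1$. Since $\int_1^\infty(l-1)r^{-l}dr=1$, we can choose $r_2>1$ and a smooth function $\mu\colon[1,\infty)\to[0,l-1)$ with
\[\mu_r<0\text{ on }[1,r_2),\qquad\mu=0\text{ on }[r_2,\infty),\qquad\lim_{r\nearrow r_2}\frac{\mu_r}{\mu}=-\infty,\qquad\int_1^\infty\mu(r)r^{-l}dr=\lambda^2.\]
Set $P(r)=\int_1^r\mu(t)t^{-l}dt$. The choice $\mu\equiv l-1$ would lead to the Schwarzschild metric.

Primes will denote derivatives with respect to $\rho$. Let $r=r(\rho)$, $\rho\geq\rho_0$, solve
\[r''=\tfrac12P_r(r),\qquad r(\rho_0)=1,\qquad r'(\rho_0)=0.\]
Then $(r')^2=P(r)$, and $r'>0$ for $\rho>\rho_0$. We normalize $\rho_0$ so that $r=\lambda\rho$ for $\rho\geq\rho_2:=r_2/\lambda$. Define
\[H=r'/\lambda=\sqrt P/\lambda.\]
Then $H=1$ for $r\geq r_2$, and $H_r=\mu/(2\lambda r^l\sqrt P)$ has the properties required in item (3).

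For $a=1$ and $f=r$, the quantities in \eqref{EQ:WARP} and \eqref{EQ:WARP2} are
\[R_1^0=R_4^0=-\frac{\mu_r}{2r^l},\qquad R_2^0=0,\qquad R_3^0=\frac{(l-1)(1-P)-\mu r^{1-l}}{r^2}.\]
So $R_1^0$ is positive on $[\rho_0,\rho_2)$ and zero afterwards. Since $P\leq1-r^{1-l}$ and $\mu<l-1$, we have $R_3^0>0$ on $[\rho_0,\infty)$. For $\rho\geq\rho_2$ it is a positive multiple of $\rho^{-2}$.

We now perturb. Choose a smooth function $\phi$ on $[\rho_0,\infty)$ that equals $\rho^{-1/2}$ near $[\rho_2,\infty)$ and for which $-r^l\phi'$ is positive with positive derivative. This is possible because $l>\frac32$. Thus
\[\phi'<0,\qquad\phi''+l\frac{r'}{r}\phi'<0.\]
For small $\kappa>0$ set
\[a=e^{\kappa^2\phi},\qquad f=re^{\kappa\phi},\qquad\hat g=d\rho^2+a^2|dx|^2+f^2ds_l^2.\]
Substituting into \eqref{EQ:WARP} and \eqref{EQ:WARP2} gives, for $\rho>\rho_0$,
\begin{align*}
R_1&=R_1^0-l\kappa\Big(\phi''+2\frac{r'}{r}\phi'\Big)+O(\kappa^2r^{-5/2}),\\
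R_2&=-\kappa^2\Big(\phi''+l\frac{r'}{r}\phi'\Big)-\kappa^2\phi'\frac{H'}{H}+O(\kappa^3r^{-5/2}),\\
R_3&=R_3^0-\kappa\phi'\frac{H'}{H}+O(\kappa r^{-5/2}),\\
R_4&=R_4^0-(l\kappa+k\kappa^2)\phi'\frac{H'}{H}.
\end{align*}
The error terms are uniform on $(\rho_0,\infty)$, and all terms containing $H'/H$ are non-negative. For $\rho\geq\rho_2$ the brackets in $R_1$ and $R_2$ equal
\[-\tfrac14\rho^{-5/2}\qquad\text{and}\qquad-\big(\tfrac l2-\tfrac34\big)\rho^{-5/2},\]
respectively. By continuity the first bracket is negative also slightly to the left of $\rho_2$, and further to the left $R_1^0$ has a positive lower bound. Hence, for small $\kappa$, we have $R_1,R_2,R_3>0$ on $(\rho_0,\infty)$ and $R_4>0$ on $(\rho_0,\rho_2)$.

At $\rho_0$ both $a'$ and $f'$ are negative. Choose $\rho_1\in(\rho_0,\rho_2)$ at which this still holds, and let $r_1=r(\rho_1)$. The boundary of $\{r\geq r_1\}$ has outward normal $-\partial_\rho$ and principal curvatures $-a'/a$ and $-f'/f$, so it is convex. This proves items (2) and (3).

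The metric $\hat g$ has the form \eqref{EQ:MODEL} with
\[1+A=e^{2\kappa^2\phi},\qquad1+A+C=e^{2\kappa\phi},\qquad1+A+B+C=1/P.\]
Item (1) follows, since $1/P=1+\beta$ and $\phi=(r/\lambda)^{-1/2}$ for $r\geq r_2$. Finally, for $r\geq r_2$ we have
\[\Delta(r^\gamma)=\gamma\lambda^2r^{\gamma-2}\big(\gamma-1+l+O(\kappa)\big),\]
which gives item (4).
\end{proof}

\end{document}
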